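\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{clm}[thm]{Claim}
\newtheorem{setup}[thm]{Setup and Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathscr O}
\newcommand{\sT}{\mathscr T}
\newcommand{\HH}{\mathrm H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Deflt}{\operatorname{Def}^{\mathrm{lt}}}
\renewcommand{\theta}{\vartheta}
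\renewcommand{\phi}{\varphi}

\title[Locally trivial deformation spaces of Calabi--Yau varieties]{The locally trivial deformation spaces of singular Calabi--Yau varieties are exactly the algebraic germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which germs occur as the locally trivial deformation space of a compact K\"ahler space with klt singularities and vanishing first Chern class: they are exactly the algebraic ones. Each of them is attained up to isomorphism, with no extra smooth factor, by a Calabi--Yau variety of any sufficiently large dimension whose singularities are nodes and one further terminal point. If one log canonical point is allowed, dimension three suffices. We also find the range in which the singular Bogomolov--Tian--Todorov theorem holds in dimension at most four.
\end{abstract}

\maketitle

\section{Introduction}

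For a compact K\"ahler manifold with vanishing first Chern class, the Bogomolov--Tian--Todorov (BTT) theorem says that the deformation space is a smooth germ. Birational geometry leads to the larger class of compact K\"ahler spaces $X$ with klt singularities and $\mathrm c_1(X) = 0$. Their flat deformations can be obstructed~\cite{Gro}, so one turns to the semiuniversal locally trivial deformation space $\Deflt(X)$. It is known to be smooth in several cases:
\begin{itemize}
\item for primitive symplectic varieties~\cite[Thm.~4.7]{BL},
\item for spaces with quotient singularities~\cite{GS},
\item for isolated quasi-homogeneous singularities, under additional hypotheses~\cite{Ima}.
\end{itemize}
Graf~\cite[Thm.~1.1]{Gra} gave a BTT theorem for $\dim X \le 4$ and $\dim X_{\mathrm{sg}} \le 1$. The general problem was raised by Bakker, Guenancia and Lehn~\cite[\S 1]{BGL}, see also~\cite[\S 8]{Gue}.

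Our main result answers the question of what $\Deflt(X)$ can be, without any hypothesis on the dimension or the singular locus. A complex space germ, reduced or not, is called \emph{algebraic} if it is isomorphic to the germ of a scheme of finite type over $\C$ at a closed point.

\begin{thm}[Classification of locally trivial deformation spaces] \label{main}
For a complex space germ $S$, the following are equivalent.
\begin{enumerate}
\item $S$ is algebraic.
\item $S \cong \Deflt(X)$ for a normal compact K\"ahler space $X$ with klt singularities and $\mathrm c_1(X) = 0 \in \HH^2(X, \mathbb R)$.
\item For every $n \gg 0$, we have $S \cong \Deflt(X)$ for an $n$-dimensional Calabi--Yau complete intersection $X = X_{6,n} \subset \PP(1^{n+1}, 2, 3)$ whose singularities are finitely many nodes and one terminal ordinary multiple point.
\end{enumerate}
\end{thm}

The exceptional point in (3) cannot be dispensed with (Remark~\ref{sharp}). Theorem~\ref{main} is in the spirit of Vakil's Murphy's law~\cite{Vak}. That law, however, concerns singularities defined over $\mathbb Z$ and realizes them only up to smooth factors. Here the coefficients are arbitrary, the germ itself is realized, and there is a converse. The absence of smooth factors gives, for instance, a Calabi--Yau counterpart of the manifolds of Bauer and Pignatelli~\cite{BP}.

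\begin{cor}[Rigid but not infinitesimally rigid] \label{fat}
Every local Artin $\C$-algebra with residue field $\C$ is the local ring of $\Deflt(X)$ for a Calabi--Yau variety $X$ with isolated terminal singularities.
\end{cor}

The dimension in Theorem~\ref{main} depends on $S$. This should be unavoidable, because $h^1(X, \sT_X)$ is bounded in a bounded family and Calabi--Yau varieties of a given dimension are expected to be bounded. For the Hodge numbers of smooth threefolds, see~\cite{Xu}. It turns out that a single log canonical point removes the restriction.

\begin{thm}[Every germ in dimension three] \label{lc}
Every algebraic germ is isomorphic to $\Deflt(X)$ for a normal projective Gorenstein threefold $X$ with $\omega_X \cong \sO_X$ and $\HH^1(X, \sO_X) = \HH^2(X, \sO_X) = 0$, which has only isolated singularities, one of them log canonical and all others terminal.
\end{thm}

Finally, we return to klt spaces of small dimension.

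\begin{thm}[Singular BTT theorem in dimension at most four] \label{four}
Let $X$ be a normal compact K\"ahler space of dimension $\le 4$ with klt singularities and $\mathrm c_1(X) = 0$. Then $\Deflt(X)$ is smooth, unless possibly a quasi-\'etale cover of $X$ is a Calabi--Yau threefold, the product of such a threefold with an elliptic curve, or a Calabi--Yau fourfold. In particular, it is smooth if $X$ is not projective.

All three exceptions are necessary. More precisely, $\Deflt$ is singular for
\begin{enumerate}
\item a Calabi--Yau threefold whose singularities are ten $A_2$ points, and for its product with any complex torus;
\item a nodal hypersurface of degree $n + 2$ in $\PP^{n+1}$, for every $n \ge 4$.
\end{enumerate}
\end{thm}

The positive part is a fairly direct consequence of~\cite{BGL, BL}, by the method of~\cite[\S 4]{Gra}. In the January 2021 version of~\cite[Thm.~1.1]{Gra}, the only exception is augmented irregularity $\wt q(X) = \dim X - 3$. The nodal sextic fourfold in~(2) shows that holonomy $\mathrm{SU}(4)$, which is not treated in the proof given there, must be excluded as well.

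Obstructed equianalytic families of hypersurfaces are a classical subject, see~\cite{GG} and its references, and the equations behind~(1) and~(2) are modelled on the surfaces $f_1 f_2 + f_3^2 f_4 = 0$ discussed by Kloosterman~\cite{Klo}. We include them for the sake of sharpness. Our main contribution is Theorems~\ref{main} and~\ref{lc}.

\subsection*{Freezing}

Both constructions separate the data defining $X$ into a part that no locally trivial deformation can move, which we call \emph{frozen}, and a small moving part. The frozen part can store arbitrary complex constants.

For Theorem~\ref{main}, the variety $X$ is a double cover of a hypersurface $M$. One singular point of high multiplicity freezes $M$ (Proposition~\ref{freeze}), while leaving us much freedom in the choice of $M$. A first set of nodes confines the branch divisor to a prescribed linear system. Each node of a second set then imposes one equation of $S$.

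For Theorem~\ref{lc}, we freeze curves on a quartic surface by means of Lefschetz pencils. The moving curves are preimages of lines, and their incidences perform arithmetic as in the constructions of von Staudt and Mn\"ev used in~\cite{Vak}.

Both methods need many singular points, and we have not settled the following.

\begin{ques}
Can $X$ in Theorem~\ref{main} be chosen to have only one singular point?
\end{ques}

\section{Notation and basic facts}

We work over $\C$. A \emph{node} is an ordinary double point. An \emph{ordinary $\mu$-fold point} is a hypersurface singularity of multiplicity $\mu$ with smooth projectivized tangent cone.

\begin{dfn}
A compact K\"ahler variety $X$ with canonical singularities and $\omega_X \cong \sO_X$ is \emph{Calabi--Yau} if no quasi-\'etale cover of $X$ carries a non-zero reflexive $p$-form with $0 < p < \dim X$. We reserve this name for $\dim X \ge 3$ and count the surfaces among the irreducible holomorphic symplectic (IHS) varieties of~\cite{BGL}.
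\end{dfn}

\begin{lem}[Equations of a germ] \label{nf}
Every algebraic germ can be defined in some $(\C^k, 0)$, $k \ge 1$, in each of the following ways.
\begin{enumerate}
\item By equations $\ell_i(s)^2 = m_i(s)$, $1 \le i \le e$, where $e \ge 1$ and the $\ell_i, m_i$ are linear forms, possibly zero.
\item By \emph{basic equations}
\[ s_j = c s_l \quad (c \in \C^*), \qquad s_j = s_l + s_l^2, \qquad s_j = s_l + s_h, \]
in which altogether no variable occurs twice, and \emph{links} $s_j = s_h = s_l$. In a link, $s_j$ belongs to a basic equation, $s_l$ belongs to none, and $s_h$ occurs nowhere else.
\end{enumerate}
\end{lem}

\begin{proof}
As $2ab = (a + b)^2 - a^2 - b^2$, every polynomial without constant term is built from the variables by the operations $ca$, $a + a^2$ and $a + b$. Adding a variable for each intermediate result does not change the germ. A final equation $a = 0$ can be written as $b = 2a$, $b = a$. This gives~(1). For~(2), replace every occurrence of a variable by a new copy and link the copy to the original.
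\end{proof}

\subsection*{Deformation theory}

Let $\mathfrak X \to B$ be a deformation of a compact complex space $X$ over a germ, and let $x \in X$. By Flenner and Kosarew~\cite{FK}, there is a closed subgerm $B_x \subset B$ such that a base change of the family is trivial at $x$ if and only if it factors through $B_x$. Put $B^{\mathrm{lt}} = \bigcap_x B_x$. For the Kuranishi space $B = \Def(X)$, this is $\Deflt(X)$. A first order deformation $g + \eps h$ of a hypersurface germ is trivial if and only if $h$ lies in the Tjurina ideal $(g, \partial g)$.

\begin{lem} \label{slice}
Let $\Deflt(X) \subset \Def' \subset \Def(X)$ be closed subgerms. Assume that a deformation of $X$ over $B = (\C^k, 0)$ is classified by a map $B \to \Def'$ which is bijective on tangent spaces. Then $\Deflt(X) \cong B^{\mathrm{lt}}$.
\end{lem}

\begin{proof}
The map is a closed embedding of $(\C^k, 0)$ into a germ of embedding dimension~$k$, hence an isomorphism. The preimage of $\Deflt(X)$ is $B^{\mathrm{lt}}$.
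\end{proof}

\begin{lem}[Weighted complete intersections] \label{wci}
Let $X \subset \PP = \PP(a_0, \dots, a_r)$ be a complete intersection of forms $F_i$ of degrees $d_i$, of dimension $n \ge 3$ and with isolated singularities. Assume that $\C^*$ acts freely on the punctured affine cone over $X$.
\begin{enumerate}
\item $\Def(X)$ is smooth, and the space of tuples of forms of degrees $d_i$ maps submersively to it. A first order deformation $(F_i + \eps F_i')$ is trivial if and only if there is a derivation $\theta$ of degree $0$ with $F_i' = \theta(F_i)$ on $X$ for all $i$.
\item If $X$ is terminal and $\sum d_i = \sum a_j$, then $X$ is Calabi--Yau.
\end{enumerate}
\end{lem}

\begin{proof}
The coordinate ring is Cohen--Macaulay. So it equals $\bigoplus_j \HH^0(\sO_X(j))$, and $\HH^p(\sO_X(j)) = 0$ for $0 < p < n$. By the Euler sequence, $\HH^1(\sT_\PP|_X) = 0$ and $\HH^0(\sT_\PP|_X)$ is spanned by the derivations of degree $0$. The conormal sequence now gives the second assertion of~(1), and shows that every first order deformation is embedded. A germ that receives a map from a smooth germ which is surjective on tangent spaces is smooth.

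In~(2), $\omega_X \cong \sO_X$ by adjunction. A quasi-\'etale cover of $X$ gives a cover of the cone that is \'etale outside codimension three. It is \'etale by purity for complete intersections~\cite[X.3.4]{SGA2}, hence trivial. So $X$ has no non-trivial quasi-\'etale covers. Reflexive forms extend to a resolution~\cite[Thm.~1.4]{GKKP}, so Hodge symmetry gives $h^0(\Omega_X^{[p]}) = h^p(\sO_X) = 0$ for $0 < p < n$.
\end{proof}

\section{Two ways of freezing}

\subsection{Freezing by one singular point}

\begin{setup} \label{ring}
Let $n \ge 755$, $N = n + 1$ and $\mu = n - 16$. Grade the ring $R = \C[x_1, \dots, x_N, z]$ by $\deg x_j = 1$ and $\deg z = 2$, and let $\mathcal E$ be its Euler derivation. Put $\PP = \operatorname{Proj} R$, with vertex $v = \{ x = 0 \}$.
\end{setup}

No attempt has been made to optimize the constants.

\begin{prp} \label{freeze}
Let $\fa \subset R$ be a homogeneous ideal such that the zero set of $\fa_{14}$ in $\PP$ has codimension $\ge 2$ and misses $v$. Let $G \in \C[x]_\mu \cdot \fa_{16} \subset R_n$ be general, and let $J \subset \C\{x\}$ be the Tjurina ideal of $G(x, 1)$.
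\begin{enumerate}
\item If $H \in R_{n + \delta}$ with $\delta \le 0$ and $H(x, 1) \in J$, then $H = \theta(G)$ for a derivation $\theta$ of $R$ of degree $\delta$. In particular, $H = 0$ if $\delta = -3$.
\item No non-zero derivation of $R$ of degree $0$ annihilates $G$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $w_1, \dots, w_m$ be a basis of $\fa_{16}$ and write $G = \sum A_\alpha w_\alpha$ with general $A_\alpha \in \C[x]_\mu$.

\begin{clm} \label{indep}
The $mN$ forms $\partial_j A_\alpha$ satisfy no non-trivial linear relation with coefficients in $\C[x]$ of degree $\le 40$.
\end{clm}

The condition is open, so we may test it on $A_\alpha = \sum_{j=1}^N \xi_{\alpha j}^\mu$ with general linear forms $\xi_{\alpha j}$. Then we have to show that $\sum c_\iota \xi_\iota^{\mu - 1} = 0$ and $\deg c_\iota \le 40$ force all $c_\iota = 0$, where $\iota$ runs over the pairs $(\alpha, j)$. Since $N + 17 \ge 17 \cdot 18$,
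\[ mN \le N \binom{N + 16}{16} \le \binom{N + 17}{18} = \dim \C[x]_{18}. \]
So for each $\iota$ there is a homogeneous differential operator $D$ of order $18$ with constant coefficients whose symbol vanishes at all $\xi_{\iota'}$ with $\iota' \ne \iota$, but not at $\xi_\iota$. In coordinates with $\xi_{\iota'} = x_1$ we have $D \in (\partial_2, \dots, \partial_N)$, so $D^{41}$ kills $c_{\iota'} \xi_{\iota'}^{\mu - 1}$. Hence it also kills $c_\iota \xi_\iota^{\mu - 1}$. Now take coordinates with $\xi_\iota = x_1$, and let $\bar c_\iota$ be the part of $c_\iota$ of top degree in $x_2, \dots, x_N$. We get $\partial_1^{738}(\bar c_\iota x_1^{\mu - 1}) = 0$. As $\mu - 1 \ge 738$, this means $c_\iota = 0$, and the claim follows.

Let $\hat R = \C[z, z^{-1}][[x]]$ and $\fn = (x_1, \dots, x_N) \hat R$. An element lies in $R + \fn^t$ if and only if its terms with a negative power of $z$ lie in $\fn^t$.

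\begin{clm} \label{divide}
Let $i \in \{14, 16\}$ and $t \ge 35$, and let $u \in \hat R$ be homogeneous of degree $\le 2$. If $\fa_i u \subset R + \fn^t$, then $u \in R + \fn^t$.
\end{clm}

By the assumption on $\fa$, two general elements $w, w' \in \fa_i$ are coprime in $R$ and invertible in $\hat R$. Write $wu \equiv r$ and $w'u \equiv r'$ modulo $\fn^t$, with $r, r' \in R_{i + \deg u}$. Then $w'r - wr' \in \fn^t$ has degree $\le 34$, so it is zero. Thus $u \equiv r/w \in R$, as claimed.

Now let $H$ be as in~(1). Setting $z = 1$ identifies the homogeneous elements of $\hat R$ of degree $i$ with the power series in $x$ of the same parity as $i$. Using also $nG = \mathcal E(G)$, we can therefore write $H = \theta(G)$, where $\theta = \theta_0 \partial_z + \sum_{j \ge 1} \theta_j \partial_j$ is homogeneous of degree $\delta$ with coefficients in $\hat R$. After subtracting the polynomial part of $\theta$, we may assume that its coefficients involve only negative powers of $z$. We must then prove $H = 0$.

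Euler's formula for the $A_\alpha$ gives
\[ \theta(G) = \sum_{\alpha, j} c_{\alpha j} \, \partial_j A_\alpha, \qquad c_{\alpha j} = w_\alpha \theta_j + \tfrac1\mu x_j \theta(w_\alpha). \]
The left-hand side has no negative powers of $z$, so $c_{\alpha j} \in R + \fn^{41}$ by Claim~\ref{indep}. Next,
\begin{equation} \label{id1}
x_l c_{\alpha j} - x_j c_{\alpha l} = w_\alpha (x_l \theta_j - x_j \theta_l).
\end{equation}
By Claim~\ref{divide}, $x_l \theta_j - x_j \theta_l$ lies in $R + \fn^{42}$, hence in $\fn^{42}$. So there is a homogeneous $\lambda$ of degree $\delta$ with $\theta_j \equiv \lambda x_j$ modulo $\fn^{41}$ for all $j \ge 1$. Put $\nu = \theta_0 - 2z\lambda$. Modulo $\fn^{41}$ we have $\theta \equiv \lambda \mathcal E + \nu \partial_z$ and
\begin{equation} \label{id2}
c_{\alpha j} \equiv \tfrac1\mu x_j T(w_\alpha), \qquad \text{where } T(w) = n \lambda w + \nu \, \partial_z w.
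\end{equation}
Hence $T(\fa_{16}) \subset R + \fn^{40}$. For $w \in \fa_{14}$,
\begin{equation} \label{id3}
x_1^2 \, T(zw) - z \, T(x_1^2 w) = x_1^2 w \nu.
\end{equation}
So $\fa_{14} \nu \subset R + \fn^{38}$. Claim~\ref{divide} gives $\nu \in R + \fn^{38}$. Then $\fa_{16} \lambda \subset R + \fn^{38}$, and it gives $\lambda \in R + \fn^{38}$ as well. All coefficients of $\theta$ thus lie in $R + \fn^{38}$, hence in $\fn^{38}$. So $H \in \fn^{\mu + 37}$. As $\deg H \le \mu + 16$, we obtain $H = 0$. The last assertion of~(1) holds because $R$ has no non-zero derivations of degree $-3$.

In~(2), Claim~\ref{indep} gives $c_{\alpha j} = 0$. Then~\eqref{id1} shows $\theta = \lambda \mathcal E + \nu \partial_z$, so that \eqref{id2} is an equality and $T(\fa_{16}) = 0$. Now~\eqref{id3} gives $\nu = 0$, and then $\lambda = 0$.
\end{proof}

\subsection{Freezing by a pencil}

The next argument is the one Vall\`es~\cite{Val} uses to produce free divisors in the plane.

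\begin{lem} \label{pencil}
Let $Y \subset \PP^3$ be a smooth quartic. Let $C$ be a union of at least two members of a Lefschetz pencil in $|\sO_Y(a)|$, including all the singular ones. Then $C$ has no non-zero locally trivial first order deformation inside $Y$.
\end{lem}

\begin{proof}
These deformations are the sections of $\sT_Y / \sT_Y(-\log C) \subset \sO_C(C)$. As $\HH^0(\sT_Y) = 0$, it suffices to show $\HH^1(\sT_Y(-\log C)) = 0$. The sheaf $\sT_Y(-\log C)$ is reflexive, hence locally free, with determinant $\sO_Y(-C)$.

Let $g_0, g_1$ span the pencil. The symplectic form turns $g_0 \, \mathrm dg_1 - g_1 \, \mathrm dg_0$ into a section $\xi$ of $\sT_Y(-\log C)(2a)$. As a vector field, $\xi$ vanishes only at the base points and at the nodes of the singular members, and it has non-zero linear part there. These are singular points of $C$, where all logarithmic vector fields vanish. Hence $\xi$ has no zeros as a section of $\sT_Y(-\log C)(2a)$. So $\sT_Y(-\log C)$ is an extension of two line bundles of the form $\sO_Y(j)$, and these have no $\HH^1$.
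\end{proof}

\section{Algebraicity}

We first show that local triviality is an algebraic condition, also for non-isolated singularities. The proof uses the isosingular loci of Ephraim~\cite{Eph}.

\begin{lem} \label{alg}
Let $\mathfrak Y \to B$ be a flat projective morphism of schemes of finite type over $\C$, with fibre $Y$ over $0 \in B$. Then the germ $B^{\mathrm{lt}}$ at $0$ is algebraic.
\end{lem}

\begin{proof}
The henselization $\sO^h_{B,0}$ is Noetherian, so it suffices to show that each $B_y$ is defined by an ideal of $\sO^h_{B,0}$.

Consider the augmented $\sO_{\mathfrak Y}$-algebra of relative principal parts of order $i$. On its flattening stratum through $y$, a local basis defines a map to the scheme of augmented algebra structures on a fixed vector space. Let $T_i$ be the preimage of the $\mathrm{GL}$-orbit of the image of $y$. Let $A$ be a local Artin algebra. An $A$-point of $\mathfrak Y$ centred at $y$ consists of $b \in B(A)$ and a section of $\mathfrak Y_b$. As orbit maps are smooth, it lies in $T_i$ if and only if the $i$-th neighbourhood of the section is a trivial pointed deformation. The ideals of the $T_i$ in $\sO_{\mathfrak Y, y}$ increase, so they stabilize and define a subscheme $T$ near $y$.

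For a point of $T(A)$, the trivializations of order $i$ form an inverse system of torsors under algebraic groups. It satisfies the Mittag-Leffler condition, so its limit is non-empty. Formal and analytic triviality agree by Artin approximation~\cite{Art}. Hence the image of $T(A)$ in $B(A)$ is $B_y(A)$. In a trivialization, each fibre of $T(A) \to B_y(A)$ is the orbit of the constant section under $\exp(\operatorname{Der} \hat\sO_{Y,y} \otimes \fm_A)$.

Write $\hat\sO_{Y,y} = \sO'[[t_1, \dots, t_r]]$ with $r$ maximal. By Zariski's lemma on derivations, all derivations of $\sO'$ take values in its maximal ideal $\fm'$. So all derivations of $\hat\sO_{Y,y}$ preserve $\fm' \hat\sO_{Y,y}$, and the orbit is the set of $A$-points of $\operatorname{Spf} \C[[t]]$. Choose regular functions $\tau_j$ on $\mathfrak Y$ near $y$ with $\tau_j|_Y \equiv t_j$ modulo $\fm_y^2$. By the implicit function theorem, each orbit has exactly one point with $\tau = 0$. So $T' = T \cap \{ \tau = 0 \}$ maps to $B_y$ by a formal isomorphism. In particular $T' \to B$ is unramified at $y$. Then $\sO^h_{B,0} \to \sO^h_{T',y}$ is surjective, and its kernel defines $B_y$.
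\end{proof}

Now let $X$ be a normal compact K\"ahler space with klt singularities and $\mathrm c_1(X) = 0$. By~\cite[Thm.~A]{BGL}, there is a quasi-\'etale cover $P_1 \times Y_1 \to X$, where $P_1$ is a product of a torus and IHS varieties, and $Y_1$ is a product of Calabi--Yau varieties. Every quasi-\'etale cover of a product is dominated by a product of quasi-\'etale covers. So no quasi-\'etale cover $Y$ of $Y_1$ has non-zero reflexive $1$-forms, reflexive $2$-forms or vector fields. In particular $\HH^1(\sO_Y) = \HH^2(\sO_Y) = 0$, and $Y$ is projective.

\begin{lem} \label{galois}
There are quasi-\'etale covers $P \to P_1$ and $Y \to Y_1$ such that $P \times Y \to X$ is Galois and its group $\Gamma$ acts diagonally.
\end{lem}

\begin{proof}
Let $P', P''$ be quasi-\'etale covers of $P_1$, and $Y', Y''$ of $Y_1$. We claim that every quasi-\'etale cover $(\gamma_1, \gamma_2) \colon P' \times Y' \to P'' \times Y''$ is a product map. The reflexive $1$- and $2$-forms on $P''$ have no common kernel, and their pullbacks come from $P'$ by the K\"unneth formula. So $\gamma_1$ factors through $P'$. For general $p \in P'$, the map $\gamma_2(p, -)$ is then quasi-\'etale. Its derivatives with respect to $p$ are vector fields on $Y'$, hence zero. This proves the claim.

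The group $\Pi = \pi_1(X_{\mathrm{reg}})$ contains $\Pi_P \times \Pi_Y = \pi_1((P_1 \times Y_1)_{\mathrm{reg}})$ with finite index. Any $g \in \Pi$ conjugates some product of finite index subgroups into $\Pi_P \times \Pi_Y$. The claim, applied to the corresponding cover, shows that $g \Pi_Y g^{-1}$ is commensurable with $\Pi_Y$. Let $\Pi_0$ be the normal core of $\Pi_P \times \Pi_Y$. The group $\Pi_0 \cap \Pi_Y$ is normal in $\Pi_0$, so it has finitely many conjugates in $\Pi$. Their intersection is normal in $\Pi$ and of finite index in $\Pi_Y$. It defines $Y$, and $P$ is obtained in the same way. The action of $\Gamma$ is diagonal by the claim.
\end{proof}

\begin{prp} \label{reduce}
The germ $\Deflt(X)$ is algebraic. It is smooth if $Y_1$ is a point. If $X = P \times Y$, then $\Deflt(X) \cong \Deflt(P) \times \Deflt(Y)$.
\end{prp}

\begin{proof}
Analytic germs are determined by their completions~\cite{Art}, so we may work with functors of Artin rings. For a compact variety $W$ with a $\Gamma$-action, let $F_W$ be the functor of locally trivial deformations, and $F_{W, \Gamma}$ that of locally trivial deformations with a lift of the action. The first is governed by the sheaf of Lie algebras $\sT_W$, see~\cite[\S 2]{BGL}. As $\Gamma$ is finite, the second is governed by the sheaf of invariant vector fields on $W/\Gamma$. Its tangent and obstruction spaces are $\HH^1(\sT_W)^\Gamma$ and $\HH^2(\sT_W)^\Gamma$. For $W = P \times Y$, the invariant vector fields form the sheaf $\sT_X$, so $F_{P \times Y, \Gamma} = F_X$.

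Since $\HH^0(\sT_Y) = \HH^1(\sO_Y) = 0$, the K\"unneth formula shows that
\[ F_{P, \Gamma} \times F_{Y, \Gamma} \longrightarrow F_X \]
is bijective on tangent spaces and injective on obstruction spaces. So the two sides have the same hull. For trivial $\Gamma$, this is the last assertion.

Choose a quasi-\'etale cover $P' \to P$ which is a product of a torus and IHS varieties. Each factor has unobstructed locally trivial deformations~\cite[Thm.~4.7]{BL}, so $F_{P'}$ is smooth by the same K\"unneth argument. Lifting vector fields gives maps $F_{P, \Gamma} \to F_P \to F_{P'}$. They are injective on obstruction spaces, by averaging and by the trace. Hence $F_{P, \Gamma}$ is smooth, which proves the second assertion.

It remains to see that $F_{Y, \Gamma}$ has an algebraic hull. Embed $Y$ by a $\Gamma$-linearized very ample line bundle without higher cohomology. Since $\HH^2(\sO_Y) = 0$, this bundle and its sections extend equivariantly over every small extension. So the $\Gamma$-fixed part of the Hilbert scheme is formally smooth over the functor of equivariant flat deformations of $Y$. Cutting it by regular functions that give coordinates on the kernel of the tangent map, we obtain an algebraic family $\mathfrak Y \to B$ which is semiuniversal for that functor. The hull of $F_{Y, \Gamma}$ is the completion of $B^{\mathrm{lt}}$, and Lemma~\ref{alg} applies.
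\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorem~\ref{main}}

Clearly (3) implies (2), and (2) implies (1) by Proposition~\ref{reduce}. Let $S = \{ \ell_i^2 = m_i \} \subset (\C^k, 0)$ be as in Lemma~\ref{nf}(1). We prove (3) for all
\[ n \ge \max \{ 755, \ 2k + 2, \ 2e \}, \]
in the notation of~\ref{ring}.

\begin{setup}[The construction]
For $1 \le i \le e$, put $a_i = x_{2i-1}$ and $b_i = x_{2i}$. Let $L_i \subset \PP$ be the line on which all other variables vanish, and let $q_i \in L_i$ be the point $a_i = 0$. The ideal $I$ of $L = \bigcup L_i$ contains $z$ and is generated in degree $\le 2$. Write
\[ \sum_{i=1}^e (a_i^4 + b_i^4) \big( a_i^2 + 2 \ell_i(s) a_i b_i + m_i(s) b_i^2 \big) = \bar\phi_0 + \sum_{j=1}^k s_j \bar\phi_j. \]
Let $\phi_j$ be the sum of $\bar\phi_j$ and a general element of $(I^2)_6$, and set $f_s = \phi_0 + \sum s_j \phi_j$. Let $\psi_1, \dots, \psi_r \in R_7$ be general, where $r = n - 2k \ge 2$. Put
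\[ Z = \{ \phi_0 = \dots = \phi_k = \psi_1 = \dots = \psi_r = 0 \}, \qquad \fa = I \cdot \big( (\phi_0, \dots, \phi_k) + (\psi_1, \dots, \psi_r)^2 \big). \]
Finally, let $G \in \C[x]_\mu \cdot \fa_{16}$ be general. With a new variable $y$ of degree $3$, define
\[ M = \{ G = 0 \} \subset \PP, \qquad X_s = \{ y^2 = f_s, \ G = 0 \} \subset \PP(1^N, 2, 3), \qquad X = X_0. \]
\end{setup}

As $z^3 \in I^2$, we have $\phi_0(v) \ne 0$. By Bertini's theorem, $\{ \phi_0 = 0 \}$ is smooth off $L$, and $Z$ is a smooth complete intersection of dimension $k$. It is disjoint from $L$ because $r \ge 2$. The zero set of $\fa_{14}$ lies in $L \cup \{ \phi_0 = \phi_1 = 0 \}$, so Proposition~\ref{freeze} applies to $G$.

The ideal $\fa$ is generated in degree $\le 16$. So on $\PP \setminus \{v\}$, the linear system in which $G$ moves generates the twisted ideal sheaf of $\fa$, and its base locus there is $L \cup Z$. Moreover,
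\[ G = \sum_{j=0}^k \sigma_j \phi_j + \sum_{a \le b} h_{ab} \psi_a \psi_b \]
with general $\sigma_j \in \C[x]_\mu I_{10}$ and $h_{ab} \in \C[x]_\mu I_2$. These two systems have no base points on $Z$. Hence
\[ \Sigma = Z \cap \{ \sigma_1 = \dots = \sigma_k = 0 \} \]
is a finite reduced complete intersection. At its points, $\sigma_0 \ne 0$ and the quadratic form $(h_{ab})$ is non-degenerate.

The locus $\{ x = 0 \}$ meets $X$ in a single point $p$, at which $y, z \ne 0$. So $\C^*$ acts freely on the punctured cone over $X$. Away from $p$, the map $X \to M$ is the double cover branched along $D = M \cap \{ \phi_0 = 0 \}$.

\begin{clm} \label{sing}
The singularities of $X$ are an ordinary $\mu$-fold point at $p$ and nodes at the points of $\Sigma$ and at $q_1, \dots, q_e$. The family $(X_s)$ is trivial at $p$ and along $\Sigma$. At $q_i$, it is trivial exactly over the subgerm $\{ \ell_i^2 = m_i \}$.
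\end{clm}

\begin{proof}
\emph{At $p$.} Setting $z = 1$ and solving for $y$ identifies $X_s$ near $p$ with $\{ G(x, 1) = 0 \} \subset \C^N$, independently of $s$. The leading form $\sum w_\alpha(0, 1) A_\alpha$ is a general form of degree $\mu$.

\emph{Off $L \cup Z \cup \{v\}$.} Here $M$ and $D$ are smooth by Bertini's theorem, and hence so is $X$.

\emph{Along $Z$.} We have $\mathrm dG = \sum \sigma_j \, \mathrm d\phi_j$. So $M$ is smooth, and $D$ is singular exactly at $\Sigma$. At a point of $\Sigma$, the functions $y$, $\psi_a$, and $\phi_j$, $\sigma_j - s_j \sigma_0$ for $j \ge 1$, are local coordinates on $\{ y^2 = f_s \}$. On this hypersurface,
\[ G = \sigma_0 y^2 + \sum_{j \ge 1} (\sigma_j - s_j \sigma_0) \phi_j + \sum h_{ab} \psi_a \psi_b. \]
By the Morse lemma with parameters, this is a trivial family of nodes.

\emph{Along $L_i$.} Here $\mathrm dG$ is a general member of a space of sections generating the twisted conormal bundle of $L_i$, which has rank $N - 1 > 1$. So $M$ is smooth along $L_i$, and $T_{q_i} M$ is a general hyperplane containing $T_{q_i} L_i$. The zeros of $\phi_0|_{L_i} = (a_i^4 + b_i^4) a_i^2$ other than $q_i$ are simple. As $L_i \subset M$, the divisor $D$ is smooth there.

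Near $q_i$, set $b_i = 1$ and choose coordinates $(a, u)$ on $M$ with $a = a_i$ and $L_i = \{ u = 0 \}$. Then
\[ f_s|_M = (1 + a^4) \big( a^2 + 2 \ell_i(s) a + m_i(s) + Q_s(a, u) \big), \qquad Q_s \in (u)^2. \]
The Hessian of $Q_0$ in $u$ at $q_i$ is the restriction of a general quadratic form to a general hyperplane, so it is non-degenerate. By the Morse lemma with parameters $a$ and $s$, the family takes the form
\[ \wt y^2 = (a + \ell_i(s))^2 + \sum \wt u_j^2 + \big( m_i(s) - \ell_i(s)^2 \big). \]
This is the pullback of the semiuniversal deformation of a node along $m_i - \ell_i^2$.
\end{proof}

Blowing up $p$ resolves it, with discrepancy $N - 1 - \mu = 16$. So $X$ is terminal. Since $6 + n = N + 2 + 3$, it is Calabi--Yau by Lemma~\ref{wci}. Let $\Def' \subset \Def(X)$ be the subgerm over which the Kuranishi family is trivial at $p$ and along $\Sigma$. By Claim~\ref{sing}, the family $(X_s)$ is classified by a map $(\C^k, 0) \to \Def'$.

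\begin{clm} \label{tangent}
This map is bijective on tangent spaces.
\end{clm}

\begin{proof}
By Lemma~\ref{wci}, after reducing modulo $y^2 - \phi_0$ and completing the square, any first order deformation of $X$ is given by
\[ y^2 = \phi_0 + \eps \phi, \qquad G + \eps (H + y H') = 0, \]
with $\phi \in R_6$, $H \in R_n$ and $H' \in R_{n-3}$. Assume that it is tangent to $\Def'$. Triviality at $p$ means
\[ H(x, 1) + \sqrt{\phi_0(x, 1)} \, H'(x, 1) \in J. \]
The ideal $J$ is stable under $x \mapsto -x$, the square root is an even unit, and the two summands have opposite parity. So both $H(x, 1)$ and $H'(x, 1)$ lie in $J$. Proposition~\ref{freeze}(1) gives $H' = 0$ and $H = \theta(G)$. Subtracting the trivial deformation defined by $\theta$, we may assume $H = 0$.

Now $M$ does not move, and triviality at the nodes of $\Sigma$ says that $\phi$ vanishes on $\Sigma$. The ideal $(\phi_0, \dots, \phi_k, \psi_1, \dots, \psi_r, \sigma_1, \dots, \sigma_k)$ is a generically reduced complete intersection, hence radical. The $\psi_a$ and $\sigma_j$ have degree $> 6$, so $\phi$ is a linear combination of $\phi_0, \dots, \phi_k$. The term $\phi_0$ is removed by rescaling $y$. This proves surjectivity.

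For injectivity, assume that $H = H' = 0$ and $\phi = \sum_{j \ge 1} c_j \phi_j$ define a trivial deformation. It is then induced by a derivation $\theta$ of $R[y]$ of degree $0$. For degree reasons $\theta(R) \subset R$, so $\theta(G) \in R \cap (G, y^2 - \phi_0) = (G)$. By Proposition~\ref{freeze}(2), $\theta|_R$ is a multiple of $\mathcal E$. Subtracting a multiple of the Euler derivation of $R[y]$, we get $\theta = (\kappa y + \gamma) \partial_y$ with $\kappa \in \C$ and $\gamma \in R_3$. Then $-\phi = 2 \kappa \phi_0 + 2 y \gamma$ on $X$, so $\phi \in \C \phi_0$. The $\phi_j$ are linearly independent, being part of a regular sequence. Hence all $c_j = 0$.
\end{proof}

Lemma~\ref{slice} and Claim~\ref{sing} now give $\Deflt(X) \cong \{ \ell_i^2 = m_i, \ 1 \le i \le e \} = S$. This proves Theorem~\ref{main}, and Corollary~\ref{fat} is a special case. \qed

\begin{rem}[Sharpness of Theorem~\ref{main}] \label{sharp}
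Nodes alone do not suffice. If $\dim \Deflt(X) = 0$, then $X$ is projective by~\cite[Thm.~B]{BGL}. By stratifying Hilbert schemes, we see that the nodal projective varieties are the fibres of countably many locally trivial families over manifolds. The fibres isomorphic to a given $X$ with $\dim \Deflt(X) = 0$ fill an open subset of the base. So there are only countably many such nodal $X$. But there are uncountably many non-isomorphic algebras $\C[a, b] / \big( (g) + (a, b)^5 \big)$, with $g$ a binary quartic.
\end{rem}

\subsection{Proof of Theorem~\ref{lc}}

Let $S \subset (\C^k, 0)$ be as in Lemma~\ref{nf}(2).

\subsubsection*{Step 1: A plane configuration}
To each variable $s_j$ we attach an affine-linear function $\lambda_j$ on $\C^2 \subset \PP^2$. We choose these generally, subject to $\lambda_j = \lambda_l + \lambda_h$ for each basic equation $s_j = s_l + s_h$. The \emph{moving lines} are $\Lambda_j(s) = \{ \lambda_j = s_j \}$. For all $s$, the line $\Lambda_j(s)$ has the same point at infinity $o_j$. Every remaining equation, counting a link as two equations, has the form $s_j = P(s_l)$ with $P'(0) \ne 0$. To it we attach the closure of $\{ \lambda_j = P(\lambda_l) \}$ as a \emph{fixed curve}. This is a line, or a smooth conic through $o_l$. We also add general lines through each $o_j$ as fixed curves, until exactly two fixed curves pass through $o_j$.

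For $s = 0$, every equation produces an ordinary triple point, which we call a \emph{relation point}. The $o_j$ are ordinary triple points too, and all other singular points of the configuration on the moving lines are nodes. Indeed, the configurations of different basic equations are in general position to each other, and the variables outside them contribute general lines. A link $s_j = s_h = s_l$ adds the lines $\lambda_h = 0$, $\lambda_h = \lambda_j$ and $\lambda_h = \lambda_l$, each of which is general. They meet each other in a general point of $\Lambda_j(0)$, a general point of $\Lambda_l(0)$, and a point on no moving line.

As $s$ varies, the configuration is trivial at all points except the relation points. At a relation point it has the form
\begin{equation} \label{d4}
u_1 u_2 (u_1 + u_2 + \delta(s)) = 0,
\end{equation}
where $\delta = 0$ is the corresponding equation of $S$. To see this, take $u_1 = \lambda_j - s_j$ and $u_2 = P(s_l) - P(\lambda_l)$, respectively $u_1 = \lambda_l - s_l$ and $u_2 = \lambda_h - s_h$.

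\subsubsection*{Step 2: A curve on a quartic}
Let $Y = \{ A = 0 \} \subset \PP^3$ be a smooth quartic. Let $\rho \colon Y \to \PP^2$ be a finite linear projection followed by a general automorphism of $\PP^2$. Then $\rho$ is \'etale over the singular points of the configuration, and each of its curves has a smooth connected preimage. Put $D_j(s) = \rho^{-1} \Lambda_j(s)$ and $D_j = D_j(0)$. The preimages of fixed curves and of relation points keep these names.

For each fixed curve $H$ in turn, choose a general pencil through $H$, and let $C_H$ be the union of $H$ and all singular members. The pencil is Lefschetz and its base points avoid the $D_j$. Its singular members are general points of the dual variety of $Y$ for $|H|$. By biduality, they are transversal to the $D_j$ and miss any given finite set. So the curve
\[ C_s = \sum_j D_j(s) + \sum_H C_H, \qquad C = C_0, \]
is reduced, and the new singular points on the $D_j$ are nodes formed by two different components. Hence the family $(C_s)$ is again trivial outside the relation points, where it is given by~\eqref{d4}.

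\subsubsection*{Step 3: The threefold}
The curve $C_s$ is cut out on $Y$ by a form $B_s$ of degree $d$. Here $d \ge 12$, since already a Lefschetz pencil of plane sections has $36$ singular members. Put $m = d - 4$, $B = B_0$ and
\[ X_s = \{ yA + B_s = 0 \} \subset \PP(1, 1, 1, 1, m), \qquad X = X_0. \]
Then $X$ is Cohen--Macaulay and $\HH^1(\sO_X) = \HH^2(\sO_X) = 0$.

At the vertex $v$, the germ of $X_s$ is the quotient of $\{ A + B_s = 0 \} \subset \C^4$ by the $m$-th roots of unity. The Jacobian ideal of $A$ contains $\fm^9$. So the usual proof of finite determinacy, with averaged vector fields, shows that the family $A + B'$, for $B'$ of degree $d$, is equivariantly trivial. Thus $(X_s)$ is trivial at $v$, and $(X, v)$ is the cone over the K3 surface $(Y, \sO_Y(m))$, which is log canonical.

The other singular points of $X$ correspond to those of $C$. If $b_s(u_1, u_2)$ is a local equation of $C_s$, then $X_s$ has the local equation $u_3 u_4 + b_s(u_1, u_2)$. These are isolated $cA$ points, hence terminal, and their Tjurina algebras are those of $C$. So $X$ is normal, and $\omega_X \cong \sO_X$ by adjunction.

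\begin{clm} \label{susp}
The map $B' \mapsto \{ yA + B + \eps B' = 0 \}$ identifies $\HH^0(\sO_C(d)) = (\C[x]/(A, B))_d$ with the space of first order deformations of $X$ that are trivial at $v$.
\end{clm}

\begin{proof}
The blow-up of the cone point is $\wt X = \{ yA + tB = 0 \}$ in a split $\PP^1$-bundle $\pi \colon \wt\PP \to \PP^3$. Its exceptional divisor is $E = \{ t = 0 \} \cong Y$. The line bundles $\sT_\pi$ and $\sT_\pi(-\wt X)$ have positive degree on the fibres and push forward to sums of line bundles. So they have no $\HH^1$ or $\HH^2$. Also $R\pi_* \sO_{\wt X} = \sO_{\PP^3}$. It follows that $\HH^1(\sT_{\wt\PP}|_{\wt X}) = 0$.

A first order deformation of $X$ that is trivial at $v$ lifts to one of $\wt X$ that is trivial near $E$. By the vanishing, it has an equation $y(A + \eps A') + t(B + \eps B')$. The normal bundle of $E$ has no sections, so $E$ extends uniquely, and $\{ A + \eps A' = 0 \}$ is the trivial deformation of $Y$. A linear change of coordinates therefore achieves $A' = 0$. As $X$ is normal, a first order deformation is determined by its restriction to $X \setminus \{v\}$. This proves surjectivity.

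Assume that $B'$ gives the trivial deformation. We have $\HH^1(X \setminus \{v\}, \sO_X) = 0$ for depth reasons. As in Lemma~\ref{wci}, we get $B' = \theta(yA + B)$ on $X$, where $\theta = \theta' + (\kappa y + \gamma(x)) \partial_y$ and $\theta'$ is a linear vector field in $x$. The coefficient of $y$ shows $\theta'(A) \in \C A$. Since $\HH^0(\sT_Y) = 0$, the field $\theta'$ is a multiple of the Euler field. Hence $B' \in (A, B)$.
\end{proof}

\subsubsection*{Step 4: Conclusion}
At a relation point $q$, the semiuniversal deformation of $X$ is
\[ u_3 u_4 + u_1 u_2 (u_1 + u_2 + \delta) + c_1 u_1 + c_2 u_2 + c_0 = 0. \]
A fibre has three nodes or a $D_4$ point exactly if the cubic in $u_1, u_2$ splits into lines, which happens exactly on the $\delta$-axis $T_q = \{ c_0 = c_1 = c_2 = 0 \}$. Let $\Def' \subset \Def(X)$ be the subgerm that maps into $T_q$ for each relation point $q$, and over which the family is trivial at all other points. It contains $\Deflt(X)$. As $(\C^k, 0)$ is reduced and $T_q$ is characterized by the singularities of the fibres, the family $(X_s)$ is classified by a map to $\Def'$. Its tangent map is injective by Claim~\ref{susp}.

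By the same claim, a tangent vector to $\Def'$ is a first order deformation of $C$ in $Y$. It is locally trivial outside the relation points, and at those it is a union of deformations of the three branches. So it splits uniquely into deformations of the $D_j$ and the $C_H$. As $C_H$ is smooth at the relation points, its deformation is locally trivial, hence zero by Lemma~\ref{pencil}.

At a point over $o_j$, the deformation of $C$ is then induced by a vector field tangent to two transversal fixed curves. Such a field vanishes at that point. So the deformation of $D_j$ is a section of $\sO_{D_j}(1)(-\rho^{-1} o_j) \cong \sO_{D_j}$. Thus $\dim T_0 \Def' \le k$, and Lemma~\ref{slice} applies. By~\eqref{d4}, it gives $\Deflt(X) \cong S$. \qed

\subsection{Proof of Theorem~\ref{four}}

By Proposition~\ref{reduce}, $\Deflt(X)$ is smooth unless the decomposition of $X$ has a Calabi--Yau factor. For $\dim X \le 4$, this leaves the three listed covers, and they are projective. The statement about products with tori follows from the same proposition once the threefold is constructed.

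Both examples are hypersurfaces $X = \{ F = 0 \}$ of degree $d$ with $F = F_1 + h w^2$. In this proof, $R$ denotes the ambient polynomial ring and $W$ the subscheme defined by the Tjurina ideals.

For (1), take $d = 6$ and
\[ F = z^3 + x_0 g + h w^2 \quad \text{on } \PP(1, 1, 1, 1, 2), \]
with general $g, h, w \in \C[x_0, \dots, x_3]$ of degrees $5, 2, 2$. By Bertini's theorem, the sextic surface $x_0 g + h w^2 = 0$ is smooth off the conic $x_0 = w = 0$. On the conic it has ten nodes, at the zeros of $g$. So $X$ has ten $A_2$ points, and $I_W = (x_0, g, w, z^2)$.

For (2), take $d = n + 2$, coordinates $t_0, t_1, t_2, x_1, \dots, x_{n-1}$, and
\[ F = x_1 g_1 + x_2 g_2 + \sum_{i=3}^{n-1} h_i x_i^2 \]
with general forms $g_i$ and $h_i$. Put $w = x_3$ and $h = h_3$. Then $X$ is smooth off the plane $x = 0$. On the plane it has nodes at $g_1 = g_2 = 0$, and $I_W = (x_1, \dots, x_{n-1}, g_1, g_2)$.

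In both cases $X$ is Calabi--Yau by Lemma~\ref{wci}, and $h$ has no zeros on $W$. Suppose that $\Deflt(X)$ is smooth. By Lemma~\ref{wci}(1), so is its preimage in $R_d$. For any $u \in R_{d - \deg w}$, the deformation $F + 2 \eps w u$ is locally trivial, because $w \in I_W$. So it extends to a locally trivial deformation modulo $\eps^3$. Near $W$, we can write the extension as
\[ F + 2 \eps w u + \eps^2 F'' = F_1 + h (w + \eps u / h)^2 + \eps^2 (F'' - u^2 / h). \]
There $\sqrt h \, w$ is one of a system of local coordinates, and $F_1$ is a function of the others. So the first two terms on the right form a trivial family. It follows that $F'' - u^2/h$ vanishes on $W$. Hence $u^2 = 0$ in the Artinian complete intersection $Q = R / (I_W, h)$. By polarization, the product of any two elements of $Q_{d - \deg w}$ is zero.

This is false in both cases. In~(1), $Q = Q' \otimes \C[z]/(z^2)$, where $Q' = \C[x]/(x_0, g, w, h)$ has socle degree $6$. So $Q'_4 \cdot z Q'_2 = z Q'_6 \ne 0$. In~(2), $Q$ is generated in degree one and has socle degree $3d - 7 \ge 2d - 2$. So $Q_{d-1} \cdot Q_{d-1} = Q_{2d-2} \ne 0$. \qed

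\end{document}
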